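\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\oP}{\overline{\mathbf{P}}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\numberwithin{equation}{section}

\begin{document}

\title[Entropy and stable manifolds for higher rank $C^1$ actions]
{Entropy rigidity and stable manifolds for $C^1$ actions of higher rank groups}
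\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37C85, 37D25, 37A35, 22F10}

\begin{abstract}
For every ergodic invariant measure of a $C^1$ action of a higher rank simple Lie group on a closed manifold, we prove that the entropy of a diagonal element is the sum of its positive weights in a fixed linear representation, and that stable manifolds exist almost everywhere. For absolutely continuous measures this gives Pesin's entropy formula. No modulus of continuity of the derivative and no domination is assumed. The results also hold for suspensions of lattice actions, where Pesin's formula extends to bi-Lipschitz actions. The main tool is a percolation argument which lets an orbit go around the region where linear approximation fails.
\end{abstract}

\maketitle

\section{Introduction}

Much of smooth ergodic theory rests on two theorems of Pesin \cite{Pe} about $C^{1+\alpha}$ diffeomorphisms: negative Lyapunov exponents produce stable manifolds, and the entropy of an absolutely continuous ergodic measure is the sum of its positive exponents. The proofs depend on the H\"older continuity of the derivative, and the first theorem is false without it, by examples of Pugh \cite{Pu} and of Bonatti, Crovisier and Shinohara \cite{BCS}.

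The rigidity theory of group actions inherits this hypothesis. Throughout the paper, $G$ is the group of real points of a simply connected, almost $\R$-simple algebraic group of real rank at least two, for example $\mathrm{SL}(n,\R)$ with $n\ge3$. We let $A$ be the identity component of a maximal split torus of $G$, and $M$ a closed Riemannian manifold of dimension $d$. Logarithms and entropies are taken to base $2$. A finite dimensional real representation $V$ of $G$ is a sum of weight spaces $V_\chi$ on which $a\in A$ acts by $2^{\chi(a)}$. We put
\[
h_V(a):=\sum_\chi \max\{\chi(a),0\}\,\dim V_\chi .
\]
If $G$ acts on $M$ by $C^1$ diffeomorphisms and $\mu$ is an ergodic invariant probability measure, Zimmer's cocycle superrigidity theorem identifies the derivative, up to a compact group, with a representation $\rho$ of $G$ on $\R^d$ (see \S\ref{ss:frames}). Together with Pesin's formula, it has the following consequence, which goes back to Furstenberg \cite{Fu} and Zimmer \cite[\S9.4]{Zi}.

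\begin{theorem}
If the action is $C^2$ and $\mu$ is a smooth volume, then $h_\mu(a)=h_\rho(a)$ for every $a\in A$. In particular, only finitely many entropy functions occur in each dimension.
\end{theorem}

Superrigidity itself needs neither of the two hypotheses of this theorem. Does entropy remain rigid for $C^1$ actions, and for arbitrary invariant measures? In class $C^1$ the general theory provides only Ruelle's inequality \cite{Ru}. For singular measures, even of smooth actions, the Ledrappier--Young formula \cite{LY} involves transverse dimensions which could a priori vary continuously. Our main result removes both hypotheses.

\begin{thm}\label{thm:G}
Let $G\to\mathrm{Diff}^1(M)$ be a continuous homomorphism and let $\mu$ be an ergodic $G$-invariant probability measure. Then there is a subrepresentation $V$ of $\rho$ such that
\[
h_\mu(a)=h_V(a)\qquad\text{for all }a\in A .
\]
If $\mu$ is absolutely continuous, one can take $V=\R^d$; that is, Pesin's formula holds.
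\end{thm}

We shall prove this in a form that includes lattices. Let $\mu$ be an ergodic invariant probability measure for an action of one of the following kinds, where $\Gamma$ is any lattice in $G$:
\begin{itemize}
\item[(A)] $G$ acts on $M$ as in Theorem~\ref{thm:G};
\item[(B)] $\Gamma$ acts on $M$ by $C^1$ diffeomorphisms;
\item[(C)] $\Gamma$ acts on $M$ by bi-Lipschitz homeomorphisms, and $\mu$ is absolutely continuous.
\end{itemize}
In case (A) let $(Y,\nu)$ be a point and $\beta(g,y)=g$. In cases (B) and (C) let $Y=G/\Gamma$ with its Haar probability measure $\nu$, and let $\beta:G\times Y\to\Gamma$ be the return cocycle. The \emph{suspension} is the ergodic action
\[
g(y,p)=(gy,\beta(g,y)p)\quad\text{of $G$ on}\quad (X,m):=(Y\times M,\nu\times\mu).
\]
It again determines a representation $\rho$. The entropy of $a$ relative to $Y$ is
\[
h_m(a|Y)=\sup_{\cQ}\lim_{n\to\infty}\frac1n\int_Y H_\mu\Big(\bigvee_{j=0}^{n-1}\beta(a^j,y)^{-1}\cQ\Big)\dif\nu(y),
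\]
where $\cQ$ ranges over finite Borel partitions of $M$. For a lattice, this is the entropy of the action along a typical geodesic of direction $a$.

\begin{thm}\label{thm:main}
In each of the cases \textup{(A)}, \textup{(B)}, \textup{(C)} there is a subrepresentation $V$ of $\rho$ such that $h_m(a|Y)=h_V(a)$ for all $a\in A$. If $\mu$ is absolutely continuous, one can take $V=\R^d$.
\end{thm}

\begin{thm}\label{thm:stable}
In cases \textup{(A)} and \textup{(B)}, suppose that $\rho$ is nontrivial, and let $a\in A\setminus\{e\}$. Then for $m$-a.e.\ $x=(y,p)$ the set
\[
W^s(x):=\Big\{q\in M:\ \limsup_{n\to\infty}\frac1n\log \dist\big(\beta(a^n,y)p,\beta(a^n,y)q\big)<0\Big\}
\]
is an injectively immersed $C^1$ submanifold, whose tangent space at $p$ is the stable Oseledets subspace of $a$.
\end{thm}

\begin{rmk}\mbox{}
\begin{enumerate}
\item Proper subrepresentations do occur. An example is Haar measure on a factor of $\mathbb T^n\times\mathbb T^n$, under the diagonal action of $\mathrm{SL}(n,\Z)$.
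\item For lattices, the theorems concern $\nu$-typical orbits in $G/\Gamma$. We do not compute the entropy of an individual element of $\Gamma$.
\end{enumerate}
\end{rmk}

Theorem~\ref{thm:G} is case (A) of Theorem~\ref{thm:main}. Pesin theory uses H\"older continuity to control an orbit during its visits to the set where the estimates are not uniform. We avoid these visits altogether, by means of the following statement about arbitrary ergodic actions of $G$. Here $U_\eta$ is the ball of radius $\eta$ about $e$ for a right-invariant Riemannian metric on $G$.

\begin{thm}\label{thm:path}
Let $G$ act ergodically on a standard probability space $(X,m)$, preserving $m$. Let $a,b\in A$ have linearly independent logarithms. For every $\eps>0$ there is $\delta>0$ with the following property. If $\Omega\subset X$ is a Borel set with $m\{x:U_1x\subset\Omega\}>1-\delta$, then there is a nonnegative integer-valued function $D$ with $\int D\dif m<\eps$ such that, for $m$-a.e.\ $x$, some sequence of integers $(n_j)_{j\in\Z}$ satisfies
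\[
a^jb^{n_j}x\in\Omega,\qquad |n_{j+1}-n_j|\le1,\qquad |n_j|\le D(a^jx)\qquad\text{for all }j.
\]
\end{thm}

When $b$ is close to $e$, the dynamics along such a path is uniformly dominated. This gives stable manifolds and a lower bound for the entropy. To treat singular measures we also show that, at most small scales, $\mu$ looks like a measure invariant under the translations of a subrepresentation.

Here is the earlier work closest to ours. Parts of Pesin theory are known in class $C^1$ in the presence of a dominated splitting \cite{ABC,ST,To} or a continuous invariant splitting \cite{CMZ}. The splitting given by superrigidity is only measurable, so these results do not apply. For $C^1$ actions of cocompact lattices, Brown, Damjanovi\'c and Zhang \cite{BDZ} proved finiteness in dimensions below the real rank, following \cite{BFH}. Brown and Lee \cite{BL} proved measure rigidity for positive entropy $C^{1+\alpha}$ actions of lattices of $\mathrm{SL}(n,\R)$ on $n$-manifolds. The techniques that we borrow are credited where they are used.

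In \S\ref{se:pre} we fix notation and recall the results we need. Theorem~\ref{thm:path} is proved in \S\ref{se:path}. The small scale structure of $\mu$ is studied in \S\ref{se:scenery}, with one technical lemma left to the appendix. Theorems~\ref{thm:main} and~\ref{thm:stable} are proved in \S\ref{se:proofs}.

\section{Preliminaries}\label{se:pre}

We write $|g|$ for the distance from $g\in G$ to $e$. Measures are completed, so that sets such as $U_\eta E$, with $E$ Borel or analytic, are measurable.

\subsection{Superrigidity and local charts}\label{ss:frames}
In cases (B) and (C) we take $\beta(g,y)=s(gy)^{-1}gs(y)$, where $s:G/\Gamma\to G$ is a Borel section with $|s(y)|\le\dist(y,\Gamma)+1$. The function $|s(y)|$ is integrable by reduction theory, and the word length of $\gamma\in\Gamma$ is $O(|\gamma|)$ by \cite{LMR}. Hence in all three cases there are $C_0\geq1$ and a nonnegative $\psi\in L^1(\nu)$ with
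\begin{equation}\label{eq:lip}
\log\Lip\big(\beta(g,y)^{\pm1}\big)\le C_0|g|+\psi(y).
\end{equation}

The derivative along $M$ is a cocycle over the suspension. In case (C) it is defined on an invariant conull set, by Rademacher's theorem. Cocycle superrigidity \cite{Zi}, in the form of \cite[Theorem 1.4]{FM}, applies to linear cocycles whose logarithmic norm, maximized over any compact subset of $G$, is integrable. By \eqref{eq:lip} it gives a representation $\rho:G\to\mathrm{GL}(d,\R)$, a compact group $K\subset\mathrm{GL}(d,\R)$ commuting with $\rho(G)$, and Borel frames $F(x):\R^d\to T_pM$, for $x=(y,p)$, such that
\begin{equation}\label{eq:super}
D_p\beta(g,y)\,F(x)=F(gx)\,\rho(g)\,\kappa(g,x),\qquad \kappa(g,x)\in K .
\end{equation}
Apply \cite[Proposition B.5]{Zi} to the equivariant map $x\mapsto F(x)K$. After replacing $X$ by an invariant conull set, we may then assume that \eqref{eq:super} holds for all $g$ and $x$. We give $\R^d$ a $K$-invariant inner product for which the weight spaces are orthogonal.

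Let $v_x(q)=F(x)^{-1}\exp_p^{-1}(q)$ for $q$ within the injectivity radius of $p$, and let
\[
f_{g,x}:=v_{gx}\circ\beta(g,y)\circ v_x^{-1}.
\]
This map is defined near $0$, and $Df_{g,x}(0)=\rho(g)\kappa(g,x)$. Fix $x$, and let $g,u$ range over a compact subset of $G$. Then:
\begin{itemize}
\item[(U)] The norms $\|F(ux)^{\pm1}\|$ are bounded, and $f_{g,ux}(v)=Df_{g,ux}(0)v+o(|v|)$ uniformly in $g,u$. In cases (A) and (B), also $Df_{g,ux}(v)\to Df_{g,ux}(0)$ uniformly in $g,u$ as $v\to0$.
\end{itemize}
Indeed, the first assertion follows from \eqref{eq:lip} and \eqref{eq:super}. The others involve a compact family of $C^1$ maps in case (A), and finitely many maps and base points in cases (B) and (C).

\subsection{Decay of correlations}
The group $G$ has Kazhdan's property (T). Moreover, there are $C,c>0$ and a Sobolev norm $\mathcal S$, defined by derivatives along $G$ of bounded order, such that
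\[
|\langle g\varphi,\varphi'\rangle|\le Ce^{-c|g|}\mathcal S(\varphi)\mathcal S(\varphi')
\]
for smooth vectors in any unitary representation without invariant vectors (\cite{Co}; see \cite[\S3]{KS}). Average the indicator function of $U_{\eta/2}E$ against a smooth probability density supported in $U_{\eta/2}$. This gives a function between $1_E$ and $1_{U_\eta E}$ whose Sobolev norm is polynomial in $1/\eta$. Consequently, in any ergodic probability preserving action,
\begin{equation}\label{eq:mix}
m(E\cap g^{-1}E)\le m(U_\eta E)^2+C\eta^{-C}e^{-c|g|}\qquad(0<\eta\le1),
\end{equation}
with constants depending only on $G$.

\subsection{Partitions and entropy}
Embed $M$ in a Euclidean space and intersect it with dyadic grids. This gives a refining sequence of finite partitions $\cQ_t$, $t\ge 0$, whose atoms have diameter less than $2^{-t}$, such that a ball of radius $R2^{-t}$, $R\ge1$, meets $O(R^d)$ atoms. Therefore
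\begin{equation}\label{eq:doubling}
\sup_q\int_{B(q,R2^{-t})}\frac{\dif\mu(p)}{\mu(\cQ_t(p))}=O(R^d),\qquad
\int\frac{\mu(B(p,R2^{-t}))}{\mu(\cQ_t(p))}\dif\mu(p)=O(R^d),
\end{equation}
where the second estimate follows from the first by integration in $q$.

We regard $\cQ_t$ also as a partition of $X$, and write $\cP_0^n=\bigvee_{j=0}^na^{-j}\cP$. We use the standard inequalities
\begin{equation}\label{eq:entropy}
\lim_{n\to\infty}\tfrac1nH(\cP_0^n|Y)\le h_m(a|Y)\le\tfrac1N\liminf_{t\to\infty}H(a^{-N}\cQ_t\,|\,\cQ_t\vee Y).
\end{equation}
They hold for every countable partition $\cP$ of $X$ of finite entropy and every $N\ge1$.

\section{Paths avoiding a small set}\label{se:path}

We prove Theorem~\ref{thm:path} by decomposing the bad times into well separated islands. Decompositions of this kind come from the work of G\'acs \cite{Ga}; we follow the form used by Durand, Romashchenko and Shen \cite{DRS} for independent noise. Estimate \eqref{eq:mix} replaces independence.

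For $z\in\Z^2$ write $zx=a^{z_1}b^{z_2}x$, and let $|z|$ be the maximum norm. For a large integer $L$ and $k\ge0$, set
\[
r_k=L^{(2k+1)^2},\qquad R_k=L^{(2k+2)^2},\qquad \delta_k=L^{-(k+10)^3}.
\]

\subsection{The probabilistic estimate}
Let $B_0(\eta)=U_\eta(X\setminus\Omega)$, with $B_0(0)=X\setminus\Omega$, and define
\[
B_{k+1}(\eta)=\{x\in B_k(\eta):\ zx\in B_k(\eta)\text{ for some }z\text{ with }r_k<|z|\le R_k\}.
\]

\begin{lem}\label{lem:prob}
If $L$ is large enough in terms of $a$ and $b$, and $m(B_0(1))\le\delta_0$, then $m(B_k(2^{-k}))\le\delta_k$ for all $k$.
\end{lem}

\begin{proof}
Membership of $x$ in $B_k(\eta)$ is a monotone function of the conditions $zx\in B_0(\eta)$ with $|z|\le\sum_{i<k}R_i\le 2r_k/L$. Conjugation by $a^{z_1}b^{z_2}$ expands distances in $G$ by at most $e^{C_1|z|}$, for a constant $C_1$. Hence
\[
U_{\eta_k}B_k(2^{-k-1})\subset B_k(2^{-k}),\qquad\text{where }\eta_k=2^{-k-1}e^{-2C_1r_k/L}.
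\]
Also $|a^{z_1}b^{z_2}|$ is bounded below by a positive multiple of $|z|$. For $|z|>r_k$ and $\eta=\eta_k$, the error term in \eqref{eq:mix} is therefore at most $e^{-c_1r_k}$ once $L$ is large, where $c_1>0$ is independent of $k$ and $L$. Assuming the conclusion for $k$ and summing over $z$, we get
\[
m(B_{k+1}(2^{-k-1}))\le 9R_k^2\big(\delta_k^2+e^{-c_1r_k}\big).
\]
Since $2(k+10)^3-(k+11)^3\ge8(k+1)^2+1$, the right side is at most $\delta_{k+1}$ for large $L$, uniformly in $k$.
\end{proof}

\subsection{Construction of the path}

\begin{lem}\label{lem:det}
Let $L$ be large. Given $S_0\subset\Z^2$, define
\[
S_{k+1}=\{z\in S_k:\ r_k<|z-z'|\le R_k\text{ for some }z'\in S_k\}.
\]
Suppose that $D_j:=\sup\{R_k:\dist((j,0),S_k)\le R_k\}$ is finite for every $j\in\Z$, where $\sup\varnothing=0$. Then there are integers $n_j$ with $(j,n_j)\notin S_0$, $|n_{j+1}-n_j|\le1$ and $|n_j|\le D_j$.
\end{lem}

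\begin{proof}
Two points of $S_k\setminus S_{k+1}$ are at distance at most $r_k$ or more than $R_k$. This set therefore splits into \emph{islands} of diameter at most $r_k$, at mutual distances greater than $R_k$.

Fix $N$ and put $\phi_N=0$. We construct functions $\phi_{N-1},\dots,\phi_0:\R\to\R$ with
\[
\Lip(\phi_k)\le\sum_{i\ge k}20r_i/R_i\le1/2 .
\]
Given $\phi_{k+1}$, call an island of $S_k\setminus S_{k+1}$ \emph{close} if it contains a point $z$ with $|z_2-\phi_{k+1}(z_1)|\le r_k$. Choose one such point as its \emph{marker}. If $z$ is a marker and $z'$ is a point of another island with $|z_1'-z_1|\le R_k$, then $|z_2'-z_2|>R_k$, and so
\begin{equation}\label{eq:far}
|z_2'-\phi_{k+1}(z_1')|>R_k/2-r_k\ge5r_k .
\end{equation}
In particular, the abscissae of distinct markers differ by more than $R_k$. We obtain $\phi_k$ by adding to $\phi_{k+1}$, for each marker $z$, the piecewise linear bump which equals $4r_k$ for $|t-z_1|\le r_k$ and vanishes for $|t-z_1|\ge R_k/3$. These bumps have disjoint supports and slopes at most $20r_k/R_k$.

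Every point of $S_k\setminus S_{k+1}$ is now at vertical distance at least $r_k$ from the graph of $\phi_k$. For points of close islands, the distance was at most $5r_k/2$ and the graph has moved by $4r_k$. For other points whose abscissa lies in the support of a bump, use \eqref{eq:far}. For the remaining points nothing has changed. Since $|\phi_0-\phi_k|\le\sum_{i<k}4r_i\le r_k/2$, the graph of $\phi_0$ is at vertical distance at least $1$ from $S_0\setminus S_N$.

Suppose that $\phi_0(j)\ne0$, and let $k$ be the largest index with $\phi_k(j)\ne0$. Then $\phi_{k+1}(j)=0$, and the marker responsible for the bump at $j$ is within $R_k$ of $(j,0)$. Thus $|\phi_0(j)|\le5r_k\le D_j$.

The integers $\lfloor\phi_0(j)+1/2\rfloor$ have all the required properties, with $S_0\setminus S_N$ in place of $S_0$. Finiteness of $D_0$ implies $\bigcap_NS_N=\varnothing$, so a diagonal subsequence as $N\to\infty$ finishes the proof.
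\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:path}]
Take $L$ so large that both lemmas apply and $\sum_k9R_k^3\delta_k<\eps$. Put $\delta=\delta_0$ and
\[
D(x)=\sup\{R_k:\ zx\in B_k(0)\text{ for some }|z|\le R_k\}.
\]
Lemma~\ref{lem:prob} gives $\int D\dif m\le\sum_k9R_k^3\delta_k<\eps$. For almost every $x$ we may apply Lemma~\ref{lem:det} to $S_0=\{z:zx\notin\Omega\}$, because then $S_k=\{z:zx\in B_k(0)\}$ and $D_j=D(a^jx)$.
\end{proof}

\section{The invariant measure at small scales}\label{se:scenery}

\subsection{Sceneries}
Let $\cM$ be the set of Radon measures on $\R^d$ with $0$ in their support, taken up to positive multiples. Put $\varphi_R(v)=\max\{1-|v|/R,0\}$. Normalizing by $\omega(\varphi_1)=1$ and using vague convergence makes $\cM$ a Polish space, on which $\mathrm{GL}(d,\R)$ acts continuously. We write $\omega-v$ for the image of $\omega$ under translation by $-v$. Note that two nonzero vague limits of multiples of one sequence of measures are proportional.

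The \emph{scenery} $\sigma_t(x)$ is the image of $\mu$ under $q\mapsto2^tv_x(q)$. Let $\bP_t$ be the law in $\cM$ of $k\sigma_t(x)$, where $x$ has law $m$ and $k\in K$ is independent and Haar distributed. By \eqref{eq:doubling} and Markov's inequality, the ratios $\sigma_t(x)(B(0,R))/\sigma_t(x)(B(0,1/R))$ are bounded in probability for each $R$, uniformly in $t$. So the sequence $(\bP_t)$ is tight. Let $\cC$ be the set of its accumulation points.

For fixed $g$, the map $\beta(g,y)$ is bi-Lipschitz and preserves $\mu$, and $2^tf_{g,x}(2^{-t}\,\cdot)\to\rho(g)\kappa(g,x)$ locally uniformly. By tightness,
\begin{equation}\label{eq:equiv}
\dist\big(\sigma_t(gx),\,\rho(g)\kappa(g,x)\sigma_t(x)\big)\longrightarrow0\quad\text{in measure as }t\to\infty .
\end{equation}
Hence every $\bP\in\cC$ is $\rho(G)$-invariant.

Fix a sequence $N_j\to\infty$ along which the limit
\begin{equation}\label{eq:theta}
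\Theta=\lim_{j\to\infty}\frac1{\ln N_j}\sum_{t=1}^{N_j}\frac1t\,\delta_{\bP_t}
\end{equation}
exists. It is a probability measure on $\cC$. Its barycentre $\oP=\int\bP\dif\Theta(\bP)$ is invariant under $\rho(G)$ and under dilation by $2$.

The next lemma says that the origin is a typical point of the limit measure. It is a version, with frames, of the Palm property of tangent distributions \cite{MP,Ho}. We prove it in the appendix.

\begin{lem}\label{lem:palm}
A Borel set $E\subset\cM$ satisfies $\oP(E)=1$ if and only if, for $\oP$-a.e.\ $\omega$, one has $\omega-v\in E$ for $\omega$-a.e.\ $v$.
\end{lem}

\subsection{Flatness}
Let $V^0$ be the space of $\rho(G)$-fixed vectors. Call $\omega\in\cM$ \emph{flat} if there is a $\rho$-invariant subspace $V$ such that $\omega$ is invariant under translations by $V$ and is supported in $V+V^0$. We may require $V\cap V^0=0$, and then $V=V(\omega)$ is unique. Its isomorphism class is the \emph{type} of $\omega$. There are finitely many types. Weight multiplicities are locally constant on the compact set of invariant subspaces, so the flat measures of each type form a closed set. This set is invariant under $K$ and $\rho(G)$.

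\begin{prop}\label{prop:flat}
$\oP$-almost every measure is flat.
\end{prop}

The proof adapts the product lemma and the high entropy argument of Einsiedler--Katok \cite{EK} and Lindenstrauss \cite{Li} to sceneries; see also \cite{EL}.

For a subspace $W$, restrict $\omega$ to $\{v:\dist(v,W)<1/j\}$ and project it orthogonally to $W$. Let $\omega^W$ be the limit in $\cM$ as $j\to\infty$, when it exists. If $w\in W$ and both sides are defined, then
\begin{equation}\label{eq:compat}
(\omega-w)^W=\omega^W-w .
\end{equation}
By the Besicovitch differentiation theorem, for $\omega$-a.e.\ $v$ the class $(\omega-v)^W$ exists and is the conditional measure of $\omega$ on $v+W$, translated by $-v$.

\begin{lem}\label{lem:product}
Let $s\in\mathrm{GL}(d,\R)$ preserve $\oP$, fix a subspace $W$ pointwise, and satisfy $s^nw'\to0$ for all $w'$ in a subspace $W'$. Then there is a $\oP$-conull set $E$ such that
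\[
(\omega-w-w')^W=\omega^W-w
\]
whenever $w\in W$, $w'\in W'$, and both $\omega$ and $\omega-w-w'$ lie in $E$.
\end{lem}

\begin{proof}
Uniqueness of conditional measures gives $(s(\omega-v))^W=(\omega-v)^W$ for $\omega$-a.e.\ $v$. By Lemma~\ref{lem:palm}, there is thus an $s$-invariant conull set on which $\omega\mapsto\omega^W$ is defined and $s$-invariant. Exhaust it, up to a null set, by increasing compact sets $E_i$ on which this map is continuous. Let $E$ consist of the measures whose forward orbit visits some $E_i$ with lower density greater than $1/2$. It is conull by the ergodic theorem.

Let $\omega$ and $\omega'=\omega-w-w'$ lie in $E$. Their orbits visit a common $E_i$ at infinitely many common times. Along a subsequence of these times, $s^n\omega\to\omega_0\in E_i$ and $s^n\omega'\to\omega_1\in E_i$. Since $s^n\omega'=s^n\omega-w-s^nw'$, we have $\omega_1=\omega_0-w$. Continuity and \eqref{eq:compat} give $(\omega')^W=\omega_1^W=\omega_0^W-w=\omega^W-w$.
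\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
Let $T(\omega)$ be the closed group of translations which multiply $\omega$ by a constant. The distance from its identity component to the union of its other components lies in $(0,\infty]$ and doubles under dilation by $2$. By Poincar\'e recurrence it is almost surely infinite, so $T(\omega)$ is a subspace. The logarithm of the multiplier is a linear form on $T(\omega)$. Its norm halves under dilation, so it vanishes almost surely. Thus $\omega$ is $T(\omega)$-invariant.

Let $S(\omega)\supset T(\omega)$ be the span of $\supp\omega$. The laws of $S(\omega)$ and $T(\omega)$ are $\rho(G)$-invariant. A recurrent point of a unipotent map on a Grassmannian is fixed, and $G$ is generated by unipotent elements. Hence $S(\omega)$ and $T(\omega)$ are almost surely $\rho$-invariant. Write $S(\omega)=T(\omega)\oplus S'$ with $S'$ invariant. It suffices to show that $S'\subset V^0$.

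Fix an inner product on the Lie algebra of $A$. For a nonzero weight $\chi$ of $\rho$, let $a_\chi\in A$ lie in the direction dual to $\chi$, with $\chi(a_\chi)=1$. Let $N_\chi$ be the expanding horospherical subgroup of $a_\chi$. Let $W$ be the space of $N_\chi$-fixed vectors of weight $\chi$, and let $W'$ be the sum of the weight spaces with $\chi'(a_\chi)<1$. For $g\in N_\chi$, Lemma~\ref{lem:product} applies to
\[
s=\tfrac12\rho(ga_\chi g^{-1})
\]
and the subspaces $W$ and $\rho(g)W'$. Let $E$ be the intersection of the resulting conull sets, over all $\chi$ and all $g$ in a countable dense subgroup of $N_\chi$. By Lemma~\ref{lem:palm}, we may assume that $\omega\in E$ and that $\omega-v\in E$ for $\omega$-a.e.\ $v$.

Suppose that $S'\not\subset V^0$, and choose a weight $\chi$ of $S'$ of maximal norm. Then $\chi\ne0$, and every other weight $\chi'$ of $S'$ has $\chi'(a_\chi)<1$. It follows that $S'_\chi\subset W$ and $S'\subset W\oplus W'$. Let $\pi:S'\to S'_\chi$ be the weight projection. For $g\in N_\chi$ we also have $S'\subset W\oplus\rho(g)W'$, and the corresponding projection to $W$ is $\pi\rho(g)^{-1}$.

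For $v\in S(\omega)$ let $v'$ be its component in $S'$, so that $\omega-v=\omega-v'$. For $\omega$-a.e.\ $v$ and every $g$ in our countable subgroup, Lemma~\ref{lem:product} gives
\begin{equation}\label{eq:two}
(\omega-v)^W=\omega^W-\pi v'=\omega^W-\pi\rho(g)^{-1}v' .
\end{equation}
We cannot have $\pi\rho(g)^{-1}=\pi$ for all these $g$. Otherwise $\ker\pi$ would be invariant under $N_\chi$ as well as under the opposite parabolic subgroup, hence under $G$. Then $S'/\ker\pi$ would be a representation whose only weight is $\chi\ne0$, which is impossible. Since the vectors $v'$ in \eqref{eq:two} span $S'$, we can choose $g$ and $v$ with
\[
z:=\pi\rho(g)^{-1}v'-\pi v'\in S'_\chi\setminus\{0\}.
\]
By the second equality in \eqref{eq:two}, translation by $z$ multiplies $\omega^W$ by a constant. By the first, almost all conditional measures of $\omega$ along $W$ are proportional to translates of $\omega^W$, so they are multiplied by the same constant. Hence $z\in T(\omega)$, contradicting $T(\omega)\cap S'=0$.
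\end{proof}

\begin{lem}\label{lem:pure}
If $\bP\in\cC$ is concentrated on flat measures, then it is concentrated on flat measures of one type.
\end{lem}

\begin{proof}
Let $\bP=\lim\bP_{t_j}$. Choose a bounded continuous $K$-invariant function $\Phi$ on $\cM$ which takes distinct constant values on the different types. Put $\Phi_j=\Phi\circ\sigma_{t_j}$. We have $\Phi\circ\rho(g)=\Phi$ on flat measures, so \eqref{eq:equiv} implies $\|\Phi_j\circ g-\Phi_j\|_2\to0$ for each $g$. By dominated convergence, the same holds after averaging over $g\in U_1$. By property (T), this averaging operator has a spectral gap on $L^2(m)$. So the variance of $\Phi_j$ tends to zero, and $\Phi$ is $\bP$-a.e.\ constant.
\end{proof}

\section{Entropy and stable manifolds}\label{se:proofs}

Fix $a\in A\setminus\{e\}$.

\subsection{The upper bound}
This is Ruelle's counting argument \cite{Ru}, restricted to the directions that carry mass.

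\begin{prop}\label{prop:upper}
If some $\bP\in\cC$ is concentrated on flat measures of type $V$, then $h_m(a|Y)\le h_V(a)$.
\end{prop}

\begin{proof}
Let $\bP=\lim\bP_{t_j}$ and $\eps>0$. Choose $C\geq 1$ such that $\|F^{\pm1}\|\le C$ outside a set of measure $\eps$. Fix $n\geq 1$, and put $g=a^n$ and $\eta=\|\rho(g)\|^{-1}$. Call $x=(y,p)$ \emph{good} at scale $t$ if the following hold:
\begin{itemize}
\item $\|F(x)^{\pm1}\|\le C$ and $\|F(gx)^{\pm1}\|\le C$;
\item $|2^tf_{g,x}(2^{-t}v)-Df_{g,x}(0)v|\le1$ for $|v|\le C$;
\item there is an invariant subspace $V'\cong V$ such that $\dist(2^tv_x(q),V'+V^0)<\eta$ for all $q\in\cQ_t(p)$ outside a set of measure at most $\eps\mu(\cQ_t(p))$.
\end{itemize}
For every $\eps'>0$, consider the measures $\omega$ such that, for some invariant $V'\cong V$,
\[
\omega\{|v|\le C:\dist(v,V'+V^0)\ge\eta\}<\eps'\,\omega\{|v|<C\}.
\]
They form an open $K$-invariant set of full $\bP$-measure. Together with \eqref{eq:doubling}, this shows that the good points at scale $t=t_j$ have measure at least $1-4\eps$ for large $j$.

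Suppose that $Q\in\cQ_t$ and that $\{y\}\times Q$ contains a good point. In the rescaled chart at its image, all but a fraction $\eps$ of $Q$ is mapped within distance $2$ of a box with sides $2C\cdot2^{n\chi(a)}$, where $\chi$ runs over the weights of $V\oplus V^0$. This part of the image meets at most $C'2^{nh_V(a)}$ atoms of $\cQ_t$, with $C'$ independent of $n$ and $t$. The whole image of any atom meets $O(\Lip(\beta(g,y))^d)$ atoms. Using \eqref{eq:lip} and integrating in $y$, we obtain
\[
H(g^{-1}\cQ_t\,|\,\cQ_t\vee Y)\le nh_V(a)+5\eps dC_0|a|n+C'',
\]
with $C''$ independent of $n$ and $t$. Now use \eqref{eq:entropy}, let $n\to\infty$, and then let $\eps\to0$.
\end{proof}

\subsection{The lower bound}
Let $\lambda_1>\dots>\lambda_r$ be the positive values of $\chi(a)$, for $\chi$ a weight of $\rho$, and put $\lambda_{r+1}=0$. Let $E_i$ be the sum of the weight spaces with $\chi(a)\ge\lambda_i$, and $\pi_i$ the orthogonal projection onto $E_i$. For an invariant subspace $V$,
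\begin{equation}\label{eq:layers}
h_V(a)=\sum_{i=1}^r(\lambda_i-\lambda_{i+1})\dim(V\cap E_i).
\end{equation}
If $r=0$ no lower bound is needed, so we assume $r\geq1$ in this subsection.

\begin{lem}\label{lem:cone}
Let $0<\eps<\min_i(\lambda_i-\lambda_{i+1})$ and $0<\theta<1$. There are a set $Z$ with $m(Z)>1-\eps$ and a countable partition $\cP$ of $X$ of finite entropy with the following property. If $x=(y,p)\in Z$ and $(y,q)\in\cP_0^n(x)$, then $v=v_x(q)$ satisfies
\[
|\pi_iv|\le\max\{\theta|v|,\,2^{-(\lambda_i-\eps)n}\},\qquad 1\le i\le r.
\]
\end{lem}

\begin{proof}
Since the rank is at least two, we can choose $b\in A$, with logarithm independent of that of $a$, such that $|\chi(b)|\le\eps/4$ for all weights $\chi$. Let $s\in\{ab^{-1},a,ab\}$. The map $Df_{s,x}(0)$ preserves $E_i$ and $E_i^\perp$. It expands the first by at least $2^{\lambda_i-\eps/4}$ and the second by at most $2^{\lambda_{i+1}+\eps/4}$. Hence there is $\eta>0$ such that, if $v$ lies in the cone $\{|\pi_iv|\ge\theta|v|\}$ and $|w-Df_{s,x}(0)v|\le\eta|v|$, then $w$ lies in the same cone and $|\pi_iw|\ge2^{\lambda_i-\eps}|\pi_iv|$.

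For small $\tau>0$, let $\Omega$ be the set of $x$ such that $\|F(x)^{-1}\|\le1/\tau$ and, for the three values of $s$, the map $f_{s,x}$ is defined on $\{|v|\le\tau\}$ and satisfies there
\[
|f_{s,x}(v)-Df_{s,x}(0)v|\le\eta|v| .
\]
By (U), the sets $\{x:U_1x\subset\Omega\}$ increase to $X$ as $\tau\to0$. Fix $\tau$ so that Theorem~\ref{thm:path} applies. Let $D$ be the resulting function, and put $Z=\{D=0\}$, with a null set removed. Define
\[
\zeta(x)=\tau^2\,2^{-C_0|b|D(x)-\psi(y)} .
\]
Following Ma\~n\'e \cite{Ma}, form $\cP$ by cutting each set $\{2^{-k-1}<\zeta\le2^{-k}\}$ along $\cQ_{k+1}$. This partition has finite entropy, since $\log\zeta$ is integrable and $\log\#\cQ_k=O(k)$.

Let $x$ and $x'=(y,q)$ be as in the statement, and let $g_j=a^jb^{n_j}$ be the path of $x$. Then $g_0=e$. For $0\le j\le n$, the points $a^jx$ and $a^jx'$ are within $\zeta(a^jx)$ of each other in their fibre. By \eqref{eq:lip}, $g_jx$ and $g_jx'$ are within $\tau^2$. Since $g_jx\in\Omega$, the coordinate $v_j$ of $g_jx'$ in the chart at $g_jx$ has norm at most $\tau$. If $v_0$ lies in the $i$-th cone, then so does every $v_j$, and $2^{(\lambda_i-\eps)n}|\pi_iv_0|\le|v_n|\le1$.
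\end{proof}

We now add up, scale by scale, the information carried by $\cP_0^n$, in the spirit of local entropy averages \cite{HS}.

\begin{prop}\label{prop:lower}
$h_m(a|Y)\ge\int h_{V(\omega)}(a)\dif\oP(\omega)$.
\end{prop}

\begin{proof}
Fix a small $\eps$, and choose $C\ge1$ with $\|F^{\pm1}\|\le C$ outside a set of measure $\eps$. Fix an integer $k\geq1$ and apply Lemma~\ref{lem:cone} with $\theta=2^{-k}$. Shrink $Z$ so that $\|F^{\pm1}\|\le C$ on $Z$ and $m(Z)>1-2\eps$. Note that $C$ does not depend on $k$. Define
\[
\Sigma_i=\{v:|v|\le C,\ |\pi_iv|\le3C\theta\},\qquad
J_i(\omega)=\log\frac{\omega\{|v|<3C\}}{\omega(\Sigma_i)} .
\]
The function $J_i$ is nonnegative, lower semicontinuous and $K$-invariant. Let $\omega$ be flat. Translate $\Sigma_i$ by the vectors of a maximal $7C\theta$-separated subset of the ball of radius $C$ in $V(\omega)\cap E_i$. The translates are disjoint, have equal measure, and lie in $\{|v|<3C\}$. Hence
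\begin{equation}\label{eq:J}
J_i(\omega)\ge k\dim(V(\omega)\cap E_i)-3d .
\end{equation}

Let $\cA=\cP_0^n\vee\{Z,X\setminus Z\}$, and consider the conditional mutual information
\[
I_t=H(\cA\,|\,\cQ_t\vee Y)-H(\cA\,|\,\cQ_{t+k}\vee Y)\ge0 .
\]
Telescoping gives $\sum_tI_t\le kH(\cA|Y)$. For $y\in Y$, an atom $P\in\cA$ with fibre $P_y$, and $Q\in\cQ_t$, compare the distributions of $\cQ_{t+k}$ under $\mu(\,\cdot\,|P_y\cap Q)$ and $\mu(\,\cdot\,|Q)$. The number $I_t$ is the average of the relative entropy of the first with respect to the second. This relative entropy is at least $-\log\mu(Q^*|Q)$, where $Q^*$ is the union of the atoms of $\cQ_{t+k}$ that meet $P_y\cap Q$.

Suppose that $t+k\le(\lambda_i-\eps)n$, and that $t$ is so large that $\exp_p^{-1}$ is $2$-Lipschitz on $B(p,2^{-t})$ for all $p$. If $P\subset Z$ and $p\in P_y\cap Q$, then Lemma~\ref{lem:cone} gives $2^tv_x(Q^*)\subset\Sigma_i$ for $x=(y,p)$. Consequently
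\[
-\log\mu(Q^*|Q)\ge J_i(\sigma_t(x))-\log\frac{\mu(B(p,3C^22^{-t}))}{\mu(\cQ_t(p))}.
\]
The last logarithm is nonnegative. By \eqref{eq:doubling} and Jensen's inequality, its integral is at most a constant $C_1$ depending only on $C$ and $M$. Therefore
\[
\frac{I_t}k\ge u_i(t)-2\eps d-\frac{C_1}k,\qquad\text{where }u_i(t):=\frac1k\int\min\{J_i,kd\}\dif\bP_t\in[0,d].
\]
Sum this over $\lambda_{i+1}n<t\le(\lambda_i-\eps)n-k$ and over $i$. As $n\to\infty$,
\begin{equation}\label{eq:sum}
\frac1nH(\cP_0^n|Y)\ge\sum_{i=1}^r\frac1n\sum_{\lambda_{i+1}n<t\le\lambda_in}u_i(t)-rd\eps-\lambda_1\Big(2d\eps+\frac{C_1}k\Big)-o(1).
\end{equation}

For any bounded sequence $u$ and $0\le\lambda'<\lambda$, exchanging the order of summation gives
\[
\sum_{n=1}^N\frac1{n^2}\sum_{\lambda'n<t\le\lambda n}u(t)=(\lambda-\lambda')\sum_{t=1}^N\frac{u(t)}t+O(1).
\]
Average \eqref{eq:sum} over $n\le N_j$ with weights $1/(n\ln N_j)$, and let $j\to\infty$. By \eqref{eq:theta}, lower semicontinuity and \eqref{eq:J}, the lower limit of the logarithmic averages of $u_i$ is at least $\int\dim(V(\omega)\cap E_i)\dif\oP-3d/k$. With \eqref{eq:entropy} and \eqref{eq:layers}, we conclude that
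\[
h_m(a|Y)\ge\int h_{V(\omega)}(a)\dif\oP-rd\eps-\lambda_1\Big(2d\eps+\frac{C_1+3d}k\Big).
\]
Let $k\to\infty$ and then $\eps\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
By Proposition~\ref{prop:flat} and Lemma~\ref{lem:pure}, $\Theta$-almost every $\bP$ is concentrated on flat measures of a single type. Let $V_1,\dots,V_l$ be the types that occur with positive $\Theta$-probability, and let $c_1,\dots,c_l$ be these probabilities. These data do not depend on $a$. Propositions~\ref{prop:upper} and~\ref{prop:lower} give
\[
\sum_ic_ih_{V_i}(a)\le h_m(a|Y)\le\min_ih_{V_i}(a)\qquad\text{for all }a\in A.
\]
Hence $h_m(a|Y)=h_{V_1}(a)$ for all $a$.

If $\mu$ is absolutely continuous, then $\sigma_t(x)$ converges to Lebesgue measure for almost every $x$, by the Lebesgue differentiation theorem. In that case $\R^d\cong V_1\oplus V^0$, and so $h_{V_1}=h_\rho$. \qed

\subsection{Proof of Theorem~\ref{thm:stable}}
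Since $\rho$ is nontrivial and $a\ne e$, some weight is negative on $a$. Let $-\lambda$ be the largest negative value of $\chi(a)$. Let $E^s$ and $E^{cu}$ be the sums of the weight spaces with $\chi(a)<0$ and $\chi(a)\ge0$ respectively. The stable Oseledets subspace at $x$ is $F(x)E^s$.

Let $0<\eps<\lambda/2$, and choose $b$ with $|\chi(b)|\le\eps/4$ as in Lemma~\ref{lem:cone}. Define $\Omega$ as in that lemma, but with the stronger condition
\[
\|Df_{s,x}(v)-Df_{s,x}(0)\|\le\eta\qquad\text{for }|v|\le\tau,
\]
where $\eta$ is small. By (U), Theorem~\ref{thm:path} applies when $\tau$ is small. Let $g_j=a^jb^{n_j}$ be the path of a typical point $x=(y,p)$. Since $D$ and $\psi$ are integrable, $D(a^jx)+\psi(a^jy)=o(j)$. By \eqref{eq:lip}, exponential rates of approach are therefore the same along $(g_j)$ and along $(a^j)$. The frames and their inverses are bounded on $\Omega$, because the ball of radius $\tau$ lies in the range of $v_x$. So these rates can be read in the charts.

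Put $f_j=f_{g_{j+1}g_j^{-1},\,g_jx}$. With a cut-off function, extend $f_j$ from $\{|v|\le\tau/2\}$ to a diffeomorphism $\tilde f_j$ of $\R^d$ whose derivative is everywhere within $O(\eta)$ of $Df_j(0)$. The linear maps $Df_j(0)$ preserve $E^s\oplus E^{cu}$. They have norm at most $2^{-\lambda+\eps/4}$ on $E^s$ and conorm at least $2^{-\eps/4}$ on $E^{cu}$.

For small $\eta$, the Hadamard--Perron theorem \cite[Theorem 6.2.8]{KH} gives $C^1$ graphs $W_j$ over $E^s$, of small slope and tangent to $E^s$ at $0$, with $\tilde f_jW_j=W_{j+1}$. On $W_j$, the map $\tilde f_j$ contracts the $E^s$-coordinate by a factor at most $2^{-\lambda+\eps}$. For any other point, the distance to the graph along $E^{cu}$ is multiplied by at least $2^{-\eps}$ at each step.

Let $q\in W^s(x)$. Apply the above with a rational $\eps$ smaller than the rate at which the orbit of $q$ approaches that of $p$. Then the iterates of $q$ eventually lie in the graphs $W_j$, so this rate is at least $\lambda-\eps$. As $\eps$ is arbitrarily small, the rate is at least $\lambda$ for every $q\in W^s(x)$.

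Now fix one value of $\eps$, and let $W_j^{\rm loc}$ be the part of $W_j$ over the open ball of radius $\tau/4$ in $E^s$. By the previous paragraph,
\[
W^s(x)=\bigcup_{j\ge0}\beta(g_j,y)^{-1}v_{g_jx}^{-1}\big(W_j^{\rm loc}\big).
\]
This is an increasing union of embedded open $C^1$ discs of dimension $\dim E^s$. By \eqref{eq:super}, they are tangent to $F(x)E^s$ at $p$. \qed

\appendix

\section{Proof of Lemma~\ref{lem:palm}}

For $R>0$ let $\cM_R=\{(\omega,v):v\in\supp\omega,\ |v|<R\}$. This is a $G_\delta$ subset of $\cM\times\R^d$, and $\iota(\omega,v)=(\omega-v,-v)$ is a continuous involution of it. Put
\[
w(\omega,v)=\frac{\varphi_R(v)}{\omega(\varphi_{2R})+(\omega-v)(\varphi_{2R})}.
\]
The measure $w(\omega,v)\dif\omega(v)$ has mass at most one. It depends only on the class of $\omega$, and does so continuously. For a law $\bP$ on $\cM$, define the measure $\bP^R=w(\omega,v)\dif\omega(v)\dif\bP(\omega)$ on $\cM_R$. It is equivalent to $\dif\omega(v)\dif\bP(\omega)$ on $\cM_R$, and its first marginal is equivalent to $\bP$.

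It therefore suffices to prove that $\oP^R$ is $\iota$-invariant for every $R$. The construction is linear in $\bP$ and commutes with $K$. So it is enough to prove invariance when $\bP$ is the limit of the laws of $\sigma_t(x)$ along a sequence $t\to\infty$.

Write $x=(y,p)$ and $x'=(y,q)$, and consider on $Y\times M\times M$ the measure
\[
\dif m_t=w\big(\sigma_t(x),2^tv_x(q)\big)\dif\mu(q)\dif\mu(p)\dif\nu(y),
\]
where $\sigma_t(x)$ is not normalized. The image of $m_t$ under $\Pi_t(x,x')=(\sigma_t(x),2^tv_x(q))$ converges weakly to $\bP^R$ on $\cM_R$. In particular these images are tight.

The $x$-marginal of $m_t$ is at most $m$. If $\|F(x)^{\pm1}\|\le C$, the density of $m_t$ is at most $2/\mu(B(p,R2^{-t}/C))$, and it vanishes unless $\dist(p,q)\le CR2^{-t}$. By the first estimate in \eqref{eq:doubling}, the $x'$-marginal of this part of $m_t$ is at most $C'm$, with $C'$ independent of $t$.

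Given $\eps>0$, Lusin's theorem and tightness now allow us to discard a set of $m_t$-measure at most $\eps$ so that two conditions hold on the rest. First, $x$ and $x'$ lie in a fixed compact set on which $F$ is continuous. Second, $\Pi_t(x,x')$ lies in a fixed compact subset of $\cM_R$.

On the remaining set, the change of coordinates from $2^tv_x$ to $2^tv_{x'}$ differs from translation by $-2^tv_x(q)$ by $o(1)$, uniformly on bounded sets. It follows that the distance from $\Pi_t(x',x)$ to $\iota\Pi_t(x,x')$ tends to zero, and that the ratio of the densities of $m_t$ at $(x',x)$ and $(x,x')$ tends to one. Both limits are uniform.

The measure $\nu\times\mu\times\mu$ is symmetric in $p$ and $q$. Hence, for every continuous $\Phi:\cM_R\to[0,1]$,
\[
\int\Phi\dif\bP^R\ge\int\Phi\circ\iota\dif\bP^R-\eps .
\]
Letting $\eps\to0$ gives $\bP^R\ge\iota_*\bP^R$. The two measures have the same mass, so they are equal. \qed

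\end{document}
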